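\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath}
\usepackage{colonequals}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\vnorm}[1]{\|#1\|}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\redb}{\partial^{*}}
\newcommand{\embolden}[1]{\textbf{#1}}

\begin{document}

\title{Gaussian Minimal Bubbles: Surface Tensions, Curvature and Sharp Stability}
\author{Claude}
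\date{Autonomous unpublished manuscript}
\subjclass[2020]{60E15, 49Q20, 60G15, 58J65}
\keywords{Gaussian, bubble, isoperimetry, stability, noise stability}

\begin{abstract}
We minimize the Gaussian surface area of a partition of $\R^{n}$ into $m$ sets of given Gaussian volumes, when the interface between the $i^{th}$ and $j^{th}$ sets is weighted by the distance between two given points $z_{i},z_{j}\in\R^{d}$. For every $m$ and every $n\geq d$, a partition into convex polyhedra is optimal. Equal weights give the Gaussian multi-bubble theorem of Milman and Neeman. The same lower bound holds on every weighted manifold with Bakry--\'{E}mery curvature at least one. For affinely independent points, we prove a stability estimate with the optimal exponent $2$ and a constant independent of $n$. Lastly, for every number of sets, we prove the Standard Simplex Conjecture for all correlations in a neighborhood of zero that does not depend on $n$. The proofs apply a Gaussian version of recent spherical moment inequalities along the heat flow.
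\end{abstract}
\maketitle

\section{Introduction}\label{secintro}

The multi-bubble problem asks how to enclose and separate several regions of prescribed volume using as little area as possible. For Lebesgue measure, two regions in $\R^{3}$ were treated in \cite{HMRR02}. The case of at most $n+1$ regions in $\R^{n}$, and its spherical analogue, were settled very recently in \cite{LWXZ26,Wan26,Xu26}.

The Gaussian version of the problem is of interest in computer science and social choice theory, since it is the small noise limit of a conjecture of Isaksson and Mossel on the stability of plurality voting \cite{IM12}. Here one divides $\R^{n}$ into $m$ sets of given measure with respect to the density
$$\gamma_{n}(x)\colonequals(2\pi)^{-n/2}e^{-\vnorm{x}^{2}/2},\qquad\forall\,x\in\R^{n}.$$
For $m=2$, half spaces are optimal \cite{ST74,Bor75}. Heilman \cite{Hei18} showed that optimal partitions depend on at most $m-1$ coordinates, and he identified them for $m=3,4$ under a growth assumption on their singular sets. Milman and Neeman \cite{MN22} proved unconditionally, for all $m\leq n+1$, that the optimal partitions are exactly the translated cones over a regular simplex.

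When $m=2$, much more is known. The inequality holds on positively curved spaces \cite{BL96}. It is stable, with the optimal exponent and a dimension-free constant \cite{BBJ17}, following \cite{MoN15,Eld15}. It also extends to noise stability \cite{Bor85}. We prove the first two statements for every $m$, and we prove the third for every $m$ when the volumes are equal and the correlation is small. In the first two statements, different interfaces may have different surface tensions.

\subsection{Gaussian Isoperimetry for One Set}\label{secone}

We first describe the argument informally for one set $\Omega\subseteq\R^{n}$ of measure $a$. It is a variant of the semigroup method of \cite{BL96}; see also \cite{Eld15}. Let $I(a)$ be the Gaussian surface area of a half space of measure $a$, so that $I''=-1/I$. Half spaces maximize the length of the first moment:
\begin{equation}\label{onemom}
\Big\|\int_{\Omega}x\gamma_{n}(x)dx\Big\|^{2}\leq I(a)^{2}.
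\end{equation}
Let $u_{t}$ be the evolution of $1_{\Omega}$ under the Ornstein--Uhlenbeck semigroup. The gradient of $u_{t}$ at a point is a multiple of the first moment of a translated and dilated copy of $\Omega$. So \eqref{onemom} gives $\vnorm{\nabla u_{t}}^{2}\leq I(u_{t})^{2}/(e^{2t}-1)$, and it follows that
$$t\mapsto(1-e^{-2t})^{-1/2}\int_{\R^{n}}I(u_{t}(x))\gamma_{n}(x)dx$$
is nonincreasing. This quantity starts at the surface area of $\Omega$ and ends at $I(a)$. We will see that the argument works for $m$ sets, once \eqref{onemom} is replaced by the matrix inequality in Lemma \ref{lemmom}.

\subsection{Gaussian Isoperimetry of Multiple Sets}

Let $\Omega=(\Omega_{1},\ldots,\Omega_{m})$ be a partition of $\R^{n}$ into sets of locally finite perimeter. Let $\Sigma_{ij}\colonequals(\redb\Omega_{i})\cap(\redb\Omega_{j})$ be the intersection of the reduced boundaries, and let $N_{ij}$ be its unit normal pointing from $\Omega_{i}$ into $\Omega_{j}$. Integrals over hypersurfaces are taken with respect to Hausdorff measure.

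\begin{prob}[\embolden{Gaussian Multi-Bubble Problem with Surface Tensions}]\label{prob1}
Let $m\geq2$. Fix distinct points $z_{1},\ldots,z_{m}\in\R^{d}$, and fix $a_{1},\ldots,a_{m}>0$ with sum $1$. Among partitions of $\R^{n}$ with $\gamma_{n}(\Omega_{i})=a_{i}$ for all $1\leq i\leq m$, minimize
$$P_{z}(\Omega)\colonequals\sum_{1\leq i<j\leq m}\vnorm{z_{i}-z_{j}}\int_{\Sigma_{ij}}\gamma_{n}(x)dx.$$
\end{prob}

The problem of \cite{Hei18,MN22} is the case where the $z_{i}$ are the vertices of a regular simplex. For $m=3$, all positive tensions satisfying the triangle inequality are allowed. In general, tensions of this form are forced by the balance of forces in any flat partition in which every three sets meet along a triple junction; compare \cite{LM94}.

By Lemma \ref{lemprofile} below, there exists $h\in\R^{m}$ such that the convex polyhedra
\begin{equation}\label{model}
\Omega_{i}^{*}\colonequals\Big\{y\in\R^{d}\colon\langle z_{i},y\rangle+h_{i}=\max_{1\leq j\leq m}\big(\langle z_{j},y\rangle+h_{j}\big)\Big\},\qquad1\leq i\leq m,
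\end{equation}
have Gaussian volumes $a_{1},\ldots,a_{m}$. Define $I_{z}(a)\colonequals P_{z}(\Omega^{*})$. For a linear isometry $R\colon\R^{d}\to\R^{n}$, define
$$\Omega_{i}^{R}\colonequals\{x\in\R^{n}\colon R^{T}x\in\Omega_{i}^{*}\},\qquad N_{ij}^{R}\colonequals R(z_{j}-z_{i})/\vnorm{z_{j}-z_{i}}.$$

\begin{assumption*}
\end{assumption*}
\begin{theorem}[\embolden{Multi-Bubble Theorem with Tensions and Curvature}]\label{thm1}
Every partition in Problem \ref{prob1} satisfies $P_{z}(\Omega)\geq I_{z}(a)$. In particular, $\Omega^{R}$ is a minimizer whenever $n\geq d$.

More generally, let $\mM$ be a complete connected Riemannian manifold without boundary, and let $\mu=e^{-V}d\mathrm{vol}$ be a probability measure on $\mM$, where $V$ is smooth and
\begin{equation}\label{cd}
\mathrm{Ric}+\nabla^{2}V\geq1.
\end{equation}
Then every partition of $\mM$ into sets of locally finite perimeter with $\mu(\Omega_{i})=a_{i}$ satisfies
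$$\sum_{1\leq i<j\leq m}\vnorm{z_{i}-z_{j}}\int_{\Sigma_{ij}}e^{-V}\geq I_{z}(a).$$
\end{theorem}

For equal tensions and $\mM=\R^{n}$, the second statement was deduced in \cite{MN22} from Caffarelli's contraction theorem. That deduction is specific to Euclidean space.

Our second result shows that almost minimal partitions are close to minimal ones. It controls both the sets and their normal vectors.

\begin{theorem}[\embolden{Sharp Dimension-Free Stability}]\label{thm2}
Let $d=m-1$, and let $z_{1},\ldots,z_{m}$ be affinely independent. There exists $c=c(z,a)>0$ with the following property. For every $n\geq d$ and every partition $\Omega$ in Problem \ref{prob1}, there is a linear isometry $R\colon\R^{d}\to\R^{n}$ such that
$$P_{z}(\Omega)-I_{z}(a)\geq c\Big(\sum_{i=1}^{m}\gamma_{n}(\Omega_{i}\triangle\Omega_{i}^{R})\Big)^{2}+c\sum_{1\leq i<j\leq m}\int_{\Sigma_{ij}}\vnorm{N_{ij}-N_{ij}^{R}}^{2}\gamma_{n}(x)dx.$$
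In particular, up to null sets, the partitions $\Omega^{R}$ are the only minimizers.
\end{theorem}

The exponent $2$ cannot be lowered; see Remark \ref{rksharp}. For equal tensions, a stability estimate in terms of first moments appears in \cite{Hei19}. It gives the exponent $4$ for three sets of equal volume, and for $m>3$ it is conditional on a further conjecture.

There is no restriction on $m$ in Theorem \ref{thm1}. So, it also applies to the unweighted problem when $m>n+1$.

\begin{cor}[\embolden{Flat Partitions with Many Sets}]\label{cor1}
Let $d=n$, and suppose $\vnorm{z_{i}-z_{j}}=1$ whenever $\Omega_{i}^{*}$ and $\Omega_{j}^{*}$ share a facet. Then $\Omega^{*}$ has the least unweighted Gaussian surface area among the partitions with the same volumes for which $\Sigma_{ij}$ is null whenever $\vnorm{z_{i}-z_{j}}>1$.
\end{cor}

For example, the Voronoi cells of a hexagonal patch of the planar triangular lattice are optimal among all partitions with the same volumes and no new adjacencies. Milman and Xu \cite{MX25} proved that such flat partitions have nonnegative second variation.

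Theorem \ref{thm1} is a special case of an inequality for vector-valued functions. For a square integrable random vector $\zeta\in\R^{d}$, define
$$W(\zeta)\colonequals\sup\E\langle\zeta,G\rangle,$$
where the supremum is over all couplings of $\zeta$ with a standard Gaussian vector $G\in\R^{d}$. Let $\vnorm{\cdot}_{*}$ be the nuclear norm of a matrix, i.e.\ the sum of its singular values.

\begin{theorem}[\embolden{Vector-Valued Isoperimetric Inequality}]\label{thm3}
Let $(\mM,\mu)$ be as in Theorem \ref{thm1}. Let $f\colon\mM\to\R^{d}$ be bounded and locally of bounded variation. Regarding $f$ as a random vector on $(\mM,\mu)$, we have
$$W(f)\leq\int_{\mM}\vnorm{Df}_{*}\,d\mu.$$
Equality holds if $(\mM,\mu)=(\R^{d},\gamma_{d})$ and $f$ is the gradient of a Lipschitz convex function.
\end{theorem}

Here the right side is the integral of $e^{-V}$ against the nuclear norm variation of the measure $Df$. Every compactly supported probability measure on $\R^{d}$ is the image of $\gamma_{d}$ under such a gradient \cite{McC95}. So, Theorem \ref{thm3} is sharp for every distribution of values of $f$.

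\subsection{Noise Stability}

Let $\Delta_{m}\subseteq\R^{m}$ be the simplex of probability vectors, with vertices $e_{1},\ldots,e_{m}$. For $\rho\in(-1,1)$ and measurable $\xi\colon\R^{n}\to\Delta_{m}$, define
$$T_{\rho}\xi(x)\colonequals\int_{\R^{n}}\xi(\rho x+\sqrt{1-\rho^{2}}\,x')d\gamma_{n}(x'),\qquad\Stab_{\rho}(\xi)\colonequals\int_{\R^{n}}\langle\xi,T_{\rho}\xi\rangle d\gamma_{n}.$$
We identify a partition $\Omega$ with the function $\sum_{i}e_{i}1_{\Omega_{i}}$. A \textbf{standard simplex partition} is a partition $\Omega^{R}$ for which the $z_{i}$ are the vertices of a regular simplex centered at the origin, and $h=0$.

\begin{conj}[\embolden{Standard Simplex Conjecture}, {\cite{IM12}}]\label{conj1}
Let $n\geq m-1$, let $\xi^{*}$ be a standard simplex partition of $\R^{n}$, and let $\xi\colon\R^{n}\to\Delta_{m}$ be measurable.
\begin{itemize}
\item[(i)] If $0<\rho<1$ and $\int\xi d\gamma_{n}=(1/m,\ldots,1/m)$, then $\Stab_{\rho}(\xi)\leq\Stab_{\rho}(\xi^{*})$.
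\item[(ii)] If $-1/(m-1)\leq\rho<0$, then $\Stab_{\rho}(\xi)\geq\Stab_{\rho}(\xi^{*})$.
\end{itemize}
\end{conj}

The analogue of (i) for unequal volumes is false \cite{HMN16}. For $m=3$, the conjecture was proven for small correlations in \cite{HT21}, and for $\rho\in[-1/2,2/5]$ in \cite{Hei26}. To our knowledge, no interval of correlations was known for any $m\geq4$.

\begin{theorem}[\embolden{Standard Simplex Conjecture for Small Correlations}]\label{thm4}
For every $m\geq3$ there exists $\rho_{m}>0$ such that Conjecture \ref{conj1} holds for all $n\geq m-1$ and all $0<\abs{\rho}\leq\rho_{m}$. In this range, equality holds only if $\xi$ is almost everywhere equal to a standard simplex partition.
\end{theorem}

Since $\rho_{m}$ does not depend on $n$, the reduction of \cite{IM12} gives the Plurality is Stablest Conjecture for $m$ candidates in the same range of correlations.

\subsection{Related Work}

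Lu, Wang, Xia and Zhang \cite{LWXZ26}, Wang \cite{Wan26} and Xu \cite{Xu26} show that an optimal assignment functional on the sphere is concave in the Gram matrix of the points $z_{i}$. They deduce a sharp inequality for the first moments of a spherical partition, and they pass to surface area using M\"{o}bius transformations. Section \ref{secvar} below is the Gaussian counterpart of their concavity and moment inequalities, and we do not claim that strategy as new. In particular, the use of rotations to cancel averages over interfaces in Lemma \ref{lemsecond} follows \cite[Section 3.2]{Wan26}. The identities in Lemma \ref{lemsmooth} appear for equal tensions in \cite{MN22}.

Our contribution is to apply the moment inequality, with arbitrary points $z_{i}$, at every point and time along a heat flow, and to make the resulting monotonicity quantitative. We use neither the existence nor the regularity of minimizers, nor the main theorem of \cite{MN22}.

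\subsection{Organization}

\begin{itemize}
\item Theorems \ref{thm1} and \ref{thm3} and Corollary \ref{cor1} are proven in Section \ref{secheat}.
\item Theorem \ref{thm2} is proven in Section \ref{secstab}.
\item Theorem \ref{thm4} is proven in Section \ref{secnoise}.
\end{itemize}
Sections \ref{secpre}, \ref{secvar} and \ref{sectrace} contain the supporting lemmas. Section \ref{secconc} lists what remains open.

\section{Preliminaries and Notation}\label{secpre}

For matrices, $\vnorm{\cdot}$ is the Hilbert--Schmidt norm. We write $z_{ij}\colonequals z_{i}-z_{j}$ and $e_{ij}\colonequals e_{i}-e_{j}$. The letters $c,C$ denote positive constants that may change from line to line and never depend on $n$.

By the structure theorem for partitions of locally finite perimeter \cite[Section 4.4]{AFP00}, the function $f=\sum_{i}z_{i}1_{\Omega_{i}}$ has derivative
\begin{equation}\label{jump}
Df=\sum_{i<j}(z_{j}-z_{i})N_{ij}^{T}\,\mathcal{H}^{n-1}|_{\Sigma_{ij}}.
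\end{equation}
So, $\int\vnorm{Df}_{*}d\gamma_{n}=P_{z}(\Omega)$, and similarly on $\mM$.

The quantity $W(\zeta)$ is unchanged when a constant is added to $\zeta$. By gluing couplings and the Cauchy--Schwarz inequality, any $\zeta,\zeta'$ on a common probability space satisfy
\begin{equation}\label{wlip}
\abs{W(\zeta)-W(\zeta')}\leq\sqrt{d}\,(\E\vnorm{\zeta-\zeta'}^{2})^{1/2}.
\end{equation}

Let $E\colonequals\{h\in\R^{m}\colon\sum_{i}h_{i}=0\}$. For a positive semidefinite operator $K$ on $E$, let $G_{K}\in E$ be a centered Gaussian vector with covariance $K$. For $h\in\R^{m}$ and $a\in\Delta_{m}$, define
\begin{equation}\label{jdef}
F(K,h)\colonequals\E\max_{1\leq i\leq m}(G_{K}+h)_{i},\qquad J(K,a)\colonequals\inf_{h\in E}\big(F(K,h)-\langle a,h\rangle\big).
\end{equation}
Translating the points $z_{i}$, we always assume that $\sum_{i}z_{i}=0$. Define $Z\colon\R^{d}\to E$ by $Zy\colonequals(\langle z_{i},y\rangle)_{i=1}^{m}$, and let $\phi(y)\colonequals\max_{i}(Zy+h)_{i}$. Then $\nabla\phi=z_{i}$ in the interior of $\Omega_{i}^{*}$. Writing $\Sigma_{ij}^{*}$ for the interfaces of $\Omega^{*}$, \eqref{jump} gives
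\begin{equation}\label{hess}
\nabla^{2}\phi=\sum_{i<j}\frac{z_{ij}z_{ij}^{T}}{\vnorm{z_{ij}}}\,\mathcal{H}^{d-1}|_{\Sigma_{ij}^{*}}.
\end{equation}

\begin{lemma}[\embolden{The Model Profile}]\label{lemprofile}
For all $a\in\Delta_{m}$, we have $0\leq J(K,a)\leq\sqrt{\tr K}$ and $\abs{J(K,a)-J(K',a)}\leq\vnorm{K^{1/2}-(K')^{1/2}}$. Suppose now that all $a_{i}$ are positive.
\begin{itemize}
\item[(i)] If $\xi\in\Delta_{m}$ is a random vector with mean $a$, coupled in any way with $G_{K}$, then $\E\langle\xi,G_{K}\rangle\leq J(K,a)$.
\item[(ii)] The infimum in \eqref{jdef} is attained, and all minimizers satisfy $\vnorm{h}\leq C(a)\sqrt{\tr K}$.
\item[(iii)] Let $K=ZZ^{T}$, where the $z_{i}$ are distinct. Then $h\in E$ is a minimizer if and only if the sets \eqref{model} have volumes $a_{i}$. If $\zeta$ equals $z_{i}$ with probability $a_{i}$, then
$$J(K,a)=W(\zeta)=I_{z}(a).$$
\end{itemize}
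\end{lemma}
\begin{proof}
Jensen's inequality gives $F(K,h)\geq\max_{i}h_{i}\geq\langle a,h\rangle$, and $F(K,0)\leq\sqrt{\tr K}$. Writing $G_{K}=K^{1/2}G_{I}$ gives the continuity estimate. Item (i) follows from $\langle\xi,G_{K}+h\rangle\leq\max_{i}(G_{K}+h)_{i}$. Item (ii) follows from $\max_{i}h_{i}-\langle a,h\rangle\geq c(a)\vnorm{h}$ for $h\in E$.

In (iii), $F(K,h)=\int\phi d\gamma_{d}$ is convex in $h$. Ties in \eqref{model} have measure zero, so its gradient is $(\gamma_{d}(\Omega_{i}^{*}))_{i=1}^{m}$. This identifies the minimizers. For a minimizer,
$$J(K,a)=\int\phi d\gamma_{d}-\langle a,h\rangle=\int\langle\nabla\phi(y),y\rangle d\gamma_{d}(y)\leq W(\zeta),$$
and $W(\zeta)\leq J(K,a)$ by (i). Integrating by parts and using \eqref{hess}, the last integral is $P_{z}(\Omega^{*})$.
\end{proof}

If $K$ is positive definite, we write $K=ZZ^{T}$ with $d=m-1$ and $Z$ invertible. The map $y\mapsto Zy+h$, for $h\in E$, carries the closure of $\Sigma_{ij}^{*}$ to the cone $\{k\in E\colon k_{i}=k_{j}=\max_{l}k_{l}\}$. So, up to a null set, $\Sigma_{ij}^{*}$ is a convex set of dimension $d-1$ that contains no line. Define
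$$w_{ij}\colonequals\frac{1}{\vnorm{z_{ij}}}\int_{\Sigma_{ij}^{*}}\gamma_{d}(y)dy>0,\qquad p(h)\colonequals\nabla_{h}F(K,h),\qquad L(h)\colonequals\nabla_{h}^{2}F(K,h).$$
We regard $L(h)$ as an operator on $E$.

\begin{lemma}[\embolden{Differentiation Formulas}]\label{lemsmooth}
Let $K$ be positive definite. Then
\begin{equation}\label{lbound}
L(h)=\sum_{i<j}w_{ij}e_{ij}e_{ij}^{T}\geq ce^{-C\vnorm{h}^{2}}I,\qquad\forall\,h\in E,
\end{equation}
where $c,C$ depend only on $K$. The map $p$ is a diffeomorphism from $E$ onto the interior of $\Delta_{m}$. The function $J$ is smooth for positive definite $K$ and interior $a$. If $a=p(h)$ and $L=L(h)$, then
\begin{equation}\label{jder}
\nabla_{a}J=-h,\qquad\nabla_{a}^{2}J=-L^{-1},\qquad\frac{d}{ds}\Big|_{s=0}J(K+sH,a)=\frac{1}{2}\tr(HL),\qquad J=\tr(KL).
\end{equation}
\end{lemma}
\begin{proof}
The function $F$ is a convolution with a Gaussian density on $E$. So, it is smooth, and its derivative in $K$ in the direction $H$ is $\frac12\tr(HL)$. Since $Z^{T}LZ=\int\nabla^{2}\phi\,d\gamma_{d}$, the formula for $L$ follows from \eqref{hess}. Each $\Sigma_{ij}^{*}$ is the translate of a fixed cone by $-Z^{-1}h$, so $w_{ij}\geq ce^{-C\vnorm{h}^{2}}$. This proves \eqref{lbound}. The assertions about $p$, the smoothness of $J$, and the first three formulas follow from Lemma \ref{lemprofile}, strict convexity and the implicit function theorem. Lastly, $\tr(KL)=\sum_{i<j}w_{ij}\vnorm{z_{ij}}^{2}=I_{z}(a)$.
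\end{proof}

\section{Second Variation and the Moment Inequality}\label{secvar}

We need the following strict form of a standard variance bound.

\begin{lemma}\label{lemvar}
Let $\Gamma\subseteq\R^{k}$ be a closed convex set with nonempty interior that contains no line. Let $v\neq0$. Under $\gamma_{k}$ conditioned on $\Gamma$, the variance of $\langle v,y\rangle$ is less than $\vnorm{v}^{2}$.
\end{lemma}
\begin{proof}
Let $\vnorm{v}=1$. The density of $t=\langle v,y\rangle$ is proportional to $\theta(t)\gamma_{1}(t)$, where $\theta(t)$ is the Gaussian measure in $v^{\perp}$ of $\{y'\in v^{\perp}\colon tv+y'\in\Gamma\}$. Marginals of log-concave functions are log-concave \cite{Pre73}, so $\theta$ is log-concave. Let $\nu$ be the Gaussian measure on $\R$ with variance $1$ and the same mean as $t$, and let $\psi$ be the density of $t$ with respect to $\nu$. Then $\psi$ is log-concave, and $\psi-1$ is orthogonal in $L_{2}(\nu)$ to all affine functions.

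If $\psi=1$ almost everywhere, then $\theta$ is a bounded exponential function, hence a positive constant. Some fixed ball in $v^{\perp}$ then meets sections of $\Gamma$ with $t$ tending to $+\infty$ and to $-\infty$. So $\Gamma$ contains a line, a contradiction.

Therefore $\psi$ is not almost everywhere $1$. By orthogonality to affine functions, the interval $\{\psi\geq1\}$ has two finite endpoints $t_{1}<t_{2}$. The variance of $t$, minus $1$, is then equal to $\int(t-t_{1})(t-t_{2})(\psi-1)d\nu<0$.
\end{proof}

\begin{lemma}[\embolden{Second Variation of the Profile}]\label{lemsecond}
Let $K$ be positive definite, let $a$ be in the interior of $\Delta_{m}$, and let $H$ be a symmetric operator on $E$. Then
$$\frac{d^{2}}{ds^{2}}\Big|_{s=0}J(K+sH,a)\leq-\frac{1}{4}\sum_{i<j}w_{ij}\frac{\langle He_{ij},e_{ij}\rangle^{2}}{\langle Ke_{ij},e_{ij}\rangle}.$$
\end{lemma}
\begin{proof}
Let $p(h)=a$. Let $\E_{ij}$ be the average over $\Sigma_{ij}^{*}$ with weight $\gamma_{d}$, and let $\Pi_{ij}$ be the orthogonal projection onto $z_{ij}^{\perp}$. For an affine vector field $X(y)=By+b$ on $\R^{d}$, let $X_{ij}\colonequals\langle X,z_{ij}\rangle$. For two such fields, define
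$$Q(X,X')\colonequals\sum_{i<j}w_{ij}\Big(\langle\Pi_{ij}B^{T}z_{ij},\Pi_{ij}(B')^{T}z_{ij}\rangle-\E_{ij}X_{ij}X'_{ij}\Big).$$
The gradient of $X_{ij}$ along $\Sigma_{ij}^{*}$ is $\Pi_{ij}B^{T}z_{ij}$. Applying Lemma \ref{lemvar} on each interface, we get
\begin{equation}\label{qpos}
\E_{ij}X_{ij}=0\quad\forall\,i<j\qquad\Longrightarrow\qquad Q(X,X)\geq0,
\end{equation}
and equality then forces $\Pi_{ij}B^{T}z_{ij}=0$ for all $i<j$.

Define $\Phi(A,b)\colonequals\int\phi(Ay+b)d\gamma_{d}(y)$. We identify the direction $(B,b)$ with the field $By+b$. By \eqref{hess} and integration by parts, the first two derivatives of $\Phi$ at $(I,0)$ satisfy
\begin{equation}\label{phider}
\Phi'(By)=\sum_{i<j}w_{ij}\langle Bz_{ij},z_{ij}\rangle,\qquad\Phi''(X,X')=\sum_{i<j}w_{ij}\E_{ij}X_{ij}X_{ij}'.
\end{equation}
(One may differentiate after mollifying $\phi$. The derivatives converge, since a change of variables expresses them as integrals of $\phi$ against Schwartz functions.)

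Let $S$ be skew-symmetric. Then $\Phi((I+sB)e^{tS},sb)$ does not depend on $t$. Taking the mixed derivative at $s=t=0$ gives $\Phi''(X,Sy)+\Phi'(BSy)=0$. Since $S^{T}z_{ij}=-Sz_{ij}$ is perpendicular to $z_{ij}$, \eqref{phider} turns this identity into
\begin{equation}\label{qrot}
Q(X,Sy)=0\qquad\text{for every affine field }X.
\end{equation}

Consider the linear map $(S,b)\mapsto(\E_{ij}\langle Sy+b,z_{ij}\rangle)_{i<j}$, where $S$ is skew-symmetric. Its domain and target both have dimension $\binom{d}{2}+d=\binom{m}{2}$. If $(S,b)$ is in its kernel, then \eqref{qpos} and \eqref{qrot} give
$$0\leq Q(Sy+b,Sy+b)=Q(b,b)=-\sum_{i<j}w_{ij}\langle b,z_{ij}\rangle^{2}.$$
So $b=0$, and the equality case of \eqref{qpos} gives $Sz_{ij}=0$ for all $i<j$, i.e.\ $S=0$. The map is therefore onto.

Now write $H=ZBZ^{T}$ with $B$ symmetric. Choose $(S,b)$ so that $By+Sy+b$ satisfies the hypothesis of \eqref{qpos}. By \eqref{qrot}, the field $X\colonequals By+b$ has $Q(X,X)\geq0$. By \eqref{jdef},
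$$J(K+sH,a)\leq\Phi\big((I+sB)^{1/2},sb/2\big)-\langle a,h+sZb/2\rangle$$
for small $s$, with equality at $s=0$. Since $(I+sB)^{1/2}=I+sB/2-s^{2}B^{2}/8+O(s^{3})$, the second derivative of the right side at $s=0$ is
$$\frac{1}{4}\sum_{i<j}w_{ij}\big(\E_{ij}X_{ij}^{2}-\vnorm{Bz_{ij}}^{2}\big)=-\frac{1}{4}Q(X,X)-\frac{1}{4}\sum_{i<j}w_{ij}\frac{\langle Bz_{ij},z_{ij}\rangle^{2}}{\vnorm{z_{ij}}^{2}}.$$
Substituting $z_{ij}=Z^{T}e_{ij}$ finishes the proof.
\end{proof}

\begin{lemma}[\embolden{Strong Concavity}]\label{lemtangent}
Let $K$ be positive definite, let $a=p(h)$, let $L=L(h)$, and let $\tau>0$. There exists $c=c(K,a,\tau)>0$ such that every positive semidefinite $K'$ with $\vnorm{K'}\leq\tau$ satisfies
$$J(K',a)\leq\frac{1}{2}J(K,a)+\frac{1}{2}\tr(K'L)-c\vnorm{K'-K}^{2}.$$
\end{lemma}
\begin{proof}
Let $H\colonequals K'-K$. The function $s\mapsto J(K+sH,a)$ is continuous on $[0,1]$, and it is smooth and concave on $[0,1)$ by Lemma \ref{lemsecond}. For $s\leq1/2$, the operator $K+sH$ lies in a fixed compact set of positive definite operators. The numbers $\langle He_{ij},e_{ij}\rangle$ determine $H$, so Lemma \ref{lemsecond} bounds the second derivative by $-c\vnorm{H}^{2}$ on $[0,1/2]$. Now use Taylor's formula and \eqref{jder}.
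\end{proof}

\begin{lemma}[\embolden{Moment Inequality}]\label{lemmom}
Let $K,a,L$ be as in Lemma \ref{lemtangent}. Let $\xi\in\Delta_{m}$ be a random vector with mean $a$, coupled in any way with a standard Gaussian vector $Y\in\R^{n}$. Define $M\colonequals\E\,\xi Y^{T}\colon\R^{n}\to E$ and $A\colonequals L^{-1}M$. Then, for some $c=c(K,a)>0$,
$$\tr(M^{T}L^{-1}M)\leq J(K,a)-c\vnorm{AA^{T}-K}^{2}.$$
\end{lemma}
\begin{proof}
Bessel's inequality gives $\vnorm{M}\leq1$, so $\vnorm{AA^{T}}\leq C(K,a)$. Let $q\colonequals\tr(M^{T}L^{-1}M)=\tr(AA^{T}L)$. By Lemmas \ref{lemprofile}(i) and \ref{lemtangent},
$$q=\E\langle\xi,AY\rangle\leq J(AA^{T},a)\leq\frac{1}{2}J(K,a)+\frac{q}{2}-c\vnorm{AA^{T}-K}^{2}.\qedhere$$
\end{proof}

\section{Proof of the Isoperimetric Inequalities}\label{secheat}

Let $(\mM,\mu)$ be as in Theorem \ref{thm1}. Let $X_{t}^{x}$ be the diffusion with generator $\mL\colonequals\Delta-\langle\nabla V,\nabla\cdot\rangle$ started at $x$, and let $P_{t}f(x)\colonequals\E f(X_{t}^{x})$. We use the following standard consequences of \eqref{cd}; see \cite{BGL14,Wan14}. The diffusion does not explode, it has a smooth positive transition density, $\mu$ is invariant, and $P_{t}f\to\int fd\mu$ in $L_{2}(\mu)$ as $t\to\infty$. For $(\R^{n},\gamma_{n})$, we have $P_{t}=T_{e^{-t}}$.

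We also use Bismut's formula \cite{EL94}, \cite[Section 2.2]{Wan14}. Let $\beta$ be the standard Brownian motion in $T_{x}\mM$ that drives $X^{x}$. Damped parallel transport gives an adapted process $\Theta_{s}$ of linear maps of $T_{x}\mM$, with operator norm at most $e^{-s}$ by \eqref{cd}. For every bounded measurable $f$ and every smooth $k$ with $\int_{0}^{t}k(s)ds=1$,
\begin{equation}\label{bismut}
\nabla P_{t}f(x)=\frac{1}{\sqrt{2}}\,\E\Big[f(X_{t}^{x})\int_{0}^{t}k(s)\Theta_{s}\,d\beta_{s}\Big].
\end{equation}

\begin{lemma}\label{lemgrad}
Fix $t>0$ and $x\in\mM$. There is a standard Gaussian vector $Y\in T_{x}\mM$, coupled with $X_{t}^{x}$, such that $\nabla P_{t}f(x)=(e^{2t}-1)^{-1/2}\,\E f(X_{t}^{x})Y$ for all bounded measurable $f$.
\end{lemma}
\begin{proof}
Let $k(s)\colonequals2e^{2s}/(e^{2t}-1)$. Let $\beta'$ be a Brownian motion in $T_{x}\mM$ independent of $\beta$, and define
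$$Y\colonequals\sqrt{\frac{e^{2t}-1}{2}}\int_{0}^{t}k(s)\Big(\Theta_{s}\,d\beta_{s}+(e^{-2s}I-\Theta_{s}\Theta_{s}^{T})^{1/2}d\beta_{s}'\Big).$$
This is the final value of a continuous martingale with deterministic quadratic variation. So, it is Gaussian, with covariance $\frac{1}{2}(e^{2t}-1)\int_{0}^{t}k(s)^{2}e^{-2s}ds\cdot I=I$. The $\beta'$ term has mean zero given $\beta$, so the claim follows from \eqref{bismut}. (For $\gamma_{n}$, the lemma is also immediate from the definition of $T_{\rho}$.)
\end{proof}

For bounded measurable $f\colon\mM\to\R^{d}$ and $t>0$, define
$$\Psi_{f}(t)\colonequals(1-e^{-2t})^{-1/2}\int_{\mM}W\big(f(X_{t}^{x})\big)d\mu(x).$$
By \eqref{wlip} and the invariance of $\mu$, both $W(f)$ and $\Psi_{f}(t)$ are continuous functions of $f\in L_{2}(\mu)$.

\begin{lemma}[\embolden{Monotonicity}]\label{lemmono}
The function $\Psi_{f}$ is nonincreasing, and $\Psi_{f}(t)\geq W(f)$ for all $t>0$.
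\end{lemma}
\begin{proof}
By continuity, we may assume that $f$ takes finitely many values $z_{1},\ldots,z_{m}$, on sets $\Omega_{i}$ of measures $a_{i}>0$, where $m\geq2$ and $\sum_{i}z_{i}=0$. Let $\xi\colonequals\sum_{i}e_{i}1_{\Omega_{i}}$ and $u(t,x)\colonequals P_{t}\xi(x)$. Then $u$ is smooth, with values in the interior of $\Delta_{m}$. Lemma \ref{lemprofile}(iii) gives $W(f(X_{t}^{x}))=J(ZZ^{T},u(t,x))$ and $W(f)=J(ZZ^{T},a)$.

Let $K\colonequals ZZ^{T}+\epsilon I$ with $\epsilon>0$, and let $L$ be the operator in \eqref{jder} at the point $u(t,x)$. By Lemma \ref{lemgrad}, $Du(t,x)=(e^{2t}-1)^{-1/2}\E\,\xi(X_{t}^{x})Y^{T}$, while $\E\,\xi(X_{t}^{x})=u(t,x)$. So, the chain rule and Lemma \ref{lemmom} give
$$(\partial_{t}-\mL)J(K,u)=\tr\big((Du)^{T}L^{-1}Du\big)\leq\frac{J(K,u)}{e^{2t}-1}.$$
That is, $v\colonequals(1-e^{-2t})^{-1/2}J(K,u)$ satisfies $(\partial_{t}-\mL)v\leq0$. Let $0<s<t$. By It\^{o}'s formula, $v(t-\tau,X_{\tau}^{x})$ is a bounded local submartingale for $0\leq\tau\leq t-s$. Therefore $v(t,\cdot)\leq P_{t-s}v(s,\cdot)$, and $\int v(t,\cdot)d\mu$ is nonincreasing in $t$. Its limit as $t\to\infty$ is $J(K,a)$, since $J(K,\cdot)$ is bounded and is continuous at $a$. Finally, let $\epsilon\to0$, using the continuity estimate in Lemma \ref{lemprofile}.
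\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We prove the stronger statement
\begin{equation}\label{chain}
W(f)\leq\Psi_{f}(t)\leq\int_{\mM}\vnorm{Df}_{*}d\mu,\qquad\forall\,t>0.
\end{equation}
The first inequality is in Lemma \ref{lemmono}. For the second, suppose first that $f$ is smooth and compactly supported. It\^{o}'s formula gives
$$f(X_{t}^{x})=f(x)+\sqrt{2}\,Df(x)\beta_{t}+\mathcal{R}_{t}^{x},$$
where $t^{-1}\E\vnorm{\mathcal{R}_{t}^{x}}^{2}$ is bounded uniformly in $x$ and $t\leq1$, and tends to $0$ as $t\to0$ for each $x$. For any matrix $A$, the singular value decomposition and the Cauchy--Schwarz inequality give $W(A\beta_{t})\leq\sqrt{t}\,\vnorm{A}_{*}$. By \eqref{wlip} and dominated convergence, $\limsup_{t\to0}\Psi_{f}(t)\leq\int\vnorm{Df}_{*}d\mu$. Lemma \ref{lemmono} now gives \eqref{chain}.

For general $f$, it suffices to approximate $f$ in $L_{2}(\mu)$ by smooth compactly supported functions, increasing the right side of \eqref{chain} by an arbitrarily small amount. Since $\mM$ is complete, there are compactly supported cutoff functions with values in $[0,1]$ that tend to $1$ and have gradients tending uniformly to $0$. Since $f$ is bounded, we may therefore assume that $f$ has compact support. Cover the support by finitely many charts in which the metric is Euclidean and $e^{-V}$ is constant, up to factors of $1+\epsilon$. Let $\eta_{\alpha}$ be a subordinate partition of unity, let $f_{\alpha,\delta}$ be the mollification of $f$ at scale $\delta$ in chart $\alpha$, and let $f_{\delta}\colonequals\sum_{\alpha}\eta_{\alpha}f_{\alpha,\delta}$. Then $f_{\delta}\to f$ in $L_{2}(\mu)$, and
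$$Df_{\delta}=\sum_{\alpha}\eta_{\alpha}Df_{\alpha,\delta}+\sum_{\alpha}(f_{\alpha,\delta}-f)(\nabla\eta_{\alpha})^{T}.$$
The last sum tends to $0$ in $L_{1}(\mu)$. By convexity of the nuclear norm in each chart, the first sum contributes at most $(1+O(\epsilon))\int\vnorm{Df}_{*}d\mu$ as $\delta\to0$. This proves \eqref{chain}.

If $f=\nabla\varphi$ with $\varphi$ convex and Lipschitz on $\R^{d}$, then $Df$ is positive semidefinite. So, $\int\vnorm{Df}_{*}d\gamma_{d}=\int\Delta\varphi\,d\gamma_{d}=\int\langle f(y),y\rangle d\gamma_{d}(y)\leq W(f)$, and equality holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Theorem \ref{thm3} to $f=\sum_{i}z_{i}1_{\Omega_{i}}$, using \eqref{jump} and Lemma \ref{lemprofile}(iii). Since $\gamma_{n}$ is a rotation invariant product measure, $P_{z}(\Omega^{R})=I_{z}(a)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The unweighted area of a competitor $\Omega$ is at least $P_{z}(\Omega)$. By Theorem \ref{thm1}, this is at least $P_{z}(\Omega^{*})$, which is the unweighted area of $\Omega^{*}$.
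\end{proof}

\section{Estimates Near a Simplicial Partition}\label{sectrace}

From now on, $d=m-1$ and the $z_{i}$ are affinely independent. We fix $K=ZZ^{T}$ and $a=p(h)$, and we write $F(\cdot)=F(K,\cdot)$, $J(\cdot)=J(K,\cdot)$ and $L=L(h)$. Constants depend only on $z$ and $a$. Integrals and $L_{p}$ norms are taken with respect to $\gamma_{n}$ unless otherwise indicated.

Given an isometry $R\colon\R^{d}\to\R^{n}$, let $U\colonequals ZR^{T}$ and $\xi^{*}\colonequals\sum_{i}e_{i}1_{\Omega_{i}^{R}}$. We write $x=(y,x')$, where $y\colonequals R^{T}x$ and $x'$ is the component of $x$ perpendicular to the range of $R$. Integration by parts gives
\begin{equation}\label{modelmom}
\int\xi^{*}(x)x^{T}=LU.
\end{equation}
For measurable $\xi\colon\R^{n}\to\Delta_{m}$, define
\begin{equation}\label{elldef}
g\colonequals\xi-\xi^{*},\qquad\ell(x)\colonequals-\langle g(x),Ux+h\rangle\geq0.
\end{equation}
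Hypercontractivity alone would bound the low degree Hermite coefficients of $g$ only up to a logarithmic loss. The next lemma avoids this loss by using $\ell$ in place of $\vnorm{g}$.

\begin{lemma}[\embolden{Trace Inequality}]\label{lemtrace}
We have
$$\Big(\int\vnorm{g}e^{\vnorm{y}^{2}/10}\Big)^{2}+\vnorm{T_{1/2}g}_{2}^{2}\leq C\int\ell\,e^{-\vnorm{y}^{2}/10}.$$
\end{lemma}
\begin{proof}
Let $\delta(y)$ be the difference between the two largest coordinates of $Zy+h$. On $\Omega_{i}^{R}$, we have $\vnorm{g}\leq2(1-\xi_{i})$ and $\ell\geq(1-\xi_{i})\delta$. So, for every $\tau>0$,
$$\vnorm{g}e^{\vnorm{y}^{2}/10}\leq2\tau^{-1}\ell\,e^{-\vnorm{y}^{2}/10}+2e^{\vnorm{y}^{2}/10}1_{\{\delta(y)\leq\tau e^{\vnorm{y}^{2}/5}\}}.$$
The set $\{\delta\leq\epsilon\}$ is contained in $\binom{m}{2}$ slabs of width $C\epsilon$. Summing over the shells $k\leq\vnorm{y}<k+1$, the $\gamma_{d}$ integral of the last term is at most
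$$C\tau\sum_{k\geq0}(k+1)^{d-1}e^{(k+1)^{2}/5-2k^{2}/5}\leq C\tau.$$
Integrating in $y$ and optimizing $\tau$, we get for each $x'$
\begin{equation}\label{fiber}
\Big(\int\vnorm{g(y,x')}e^{\vnorm{y}^{2}/10}d\gamma_{d}(y)\Big)^{2}\leq C\int\ell(y,x')e^{-\vnorm{y}^{2}/10}d\gamma_{d}(y).
\end{equation}
Integrating in $x'$ and using the Cauchy--Schwarz inequality bounds the first term in the lemma.

By Mehler's formula, the kernel of $T_{1/2}$ with respect to $\gamma_{d}$, with one variable fixed at $y$, has $L_{2}(\gamma_{d})$ norm $(16/15)^{d/4}e^{\vnorm{y}^{2}/10}$. So, by Minkowski's inequality, the left side of \eqref{fiber} controls $\vnorm{T_{1/2}[g(\cdot,x')]}_{L_{2}(\gamma_{d})}^{2}$. Integrate in $x'$, and recall that $T_{1/2}$ is a contraction in that variable.
\end{proof}

We also need a bound for the remainder in the linearization of $J$ that holds up to the boundary of $\Delta_{m}$. For $u\in\Delta_{m}$ and $k\in E$, define
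$$\mB(u,k)\colonequals J(p(k))-\langle k,u-p(k)\rangle-J(u).$$

\begin{lemma}\label{lembreg}
For all $u\in\Delta_{m}$ and $k\in E$, we have $\mB(u,k)\leq Ce^{C\vnorm{k}^{2}}\vnorm{u-p(k)}^{2}$.
\end{lemma}
\begin{proof}
Let $v\colonequals p(k)$. By \eqref{jdef},
$$\mB(u,k)=\sup_{b\in E}\Big(\langle u-v,b\rangle-\big[F(k+b)-F(k)-\langle v,b\rangle\big]\Big).$$
By \eqref{lbound} and convexity, the term in square brackets is at least $\theta\min(\vnorm{b}^{2},\vnorm{b})$, where $\theta=ce^{-C\vnorm{k}^{2}}$. If $\vnorm{u-v}\leq\theta$, then $\mB(u,k)\leq\vnorm{u-v}^{2}/(4\theta)$. Otherwise, since $J$ is bounded, $\mB(u,k)\leq C(1+\vnorm{k})\leq C(1+\vnorm{k})\theta^{-2}\vnorm{u-v}^{2}$.
\end{proof}

\section{Proof of Sharp Stability}\label{secstab}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $P_{z}(\Omega)<\infty$. Let $\xi\colonequals\sum_{i}e_{i}1_{\Omega_{i}}$, and define
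$$M\colonequals\int\xi(x)x^{T},\qquad A\colonequals L^{-1}M,\qquad q\colonequals\tr(A^{T}LA).$$

\textbf{Step 1}. We choose the isometry. Since $n\geq d$, we can write $A=(AA^{T})^{1/2}O$, where $O\colon\R^{n}\to E$ and $OO^{T}=I$. Let $U\colonequals K^{1/2}O$. Then $UU^{T}=K$, so $U=ZR^{T}$ for an isometry $R$. Define $g,\ell$ by \eqref{elldef}, and let
$$D\colonequals\int\ell,\qquad\Xi\colonequals A-U.$$
Note that $\int g=0$. By \eqref{modelmom} and \eqref{jder}, we have $\int gx^{T}=L\Xi$ and
\begin{equation}\label{dform}
D=J(a)-\tr(U^{T}M)=-\tr(U^{T}L\Xi).
\end{equation}
Expanding $q=\tr((U+\Xi)^{T}L(U+\Xi))$ therefore gives
\begin{equation}\label{qform}
J(a)-q=2D-\tr(\Xi^{T}L\Xi).
\end{equation}

Let $H\colonequals(AA^{T})^{1/2}-K^{1/2}$, so that $\vnorm{\Xi}=\vnorm{H}$. Pairing the identity $AA^{T}-K=(AA^{T})^{1/2}H+HK^{1/2}$ with $H$ shows that $\vnorm{H}\leq C\vnorm{AA^{T}-K}$. Lemma \ref{lemmom} then gives $\tr(\Xi^{T}L\Xi)\leq C(J(a)-q)$. Together with \eqref{qform}, this implies
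\begin{equation}\label{momgap}
J(a)-q\geq c_{0}D
\end{equation}
for some $c_{0}=c_{0}(z,a)>0$.

\textbf{Step 2}. We expand the monotone quantity at a fixed large time. Let $0<r\leq1/4$ and $s\colonequals\sqrt{1-r^{2}}$. Applying \eqref{chain} to $\sum_{i}z_{i}1_{\Omega_{i}}$ with $e^{-t}=r$, we get
\begin{equation}\label{pbound}
sP_{z}(\Omega)\geq\int J(T_{r}\xi).
\end{equation}
For the model partition,
$$T_{r}\xi^{*}(x)=p(k_{x}),\qquad k_{x}\colonequals(h+rUx)/s.$$
Let $X,Y\in\R^{n}$ be independent standard Gaussian vectors. Then $J(p(k_{x}))=\E\langle\xi^{*}(rx+sY),UY\rangle$, by the proof of Lemma \ref{lemprofile}(iii). Since $\E(Y\,|\,rX+sY)=s(rX+sY)$, we get $\int J(T_{r}\xi^{*})=sJ(a)$.

Let $\omega\colonequals T_{r}g$. Since $T_{r}$ is self-adjoint and $\int g=0$, we have $\int\langle k_{x},\omega\rangle=-r^{2}D/s$. So, by the definition of $\mB$,
\begin{equation}\label{expand}
\int J(T_{r}\xi)=sJ(a)+\frac{r^{2}}{s}D-\int\mB(T_{r}\xi(x),k_{x}).
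\end{equation}

\textbf{Step 3}. We estimate the remainder. We claim that, for all $x\in\R^{n}$,
\begin{equation}\label{pointwise}
\mB(T_{r}\xi(x),k_{x})\leq\frac{1}{2}\langle L^{-1}\omega,\omega\rangle+Ce^{Cr^{2}\vnorm{y}^{2}}\big(r+r\vnorm{y}+\vnorm{\omega}\big)\vnorm{\omega}^{2}.
\end{equation}
Indeed, suppose $r+r\vnorm{y}+\vnorm{\omega}$ is less than a suitable small constant. Then $T_{r}\xi(x)$ and $p(k_{x})$ lie in a fixed compact neighborhood of $a$ in the interior of $\Delta_{m}$, within distance $C(r+r\vnorm{y}+\vnorm{\omega})$ of $a$. In this case, \eqref{pointwise} is Taylor's formula with \eqref{jder}. In the remaining case, it follows from Lemma \ref{lembreg}, since $\vnorm{k_{x}}^{2}\leq C+Cr^{2}\vnorm{y}^{2}$.

Nelson's inequality $\vnorm{T_{1/\sqrt{3}}\varphi}_{4}\leq\vnorm{\varphi}_{2}$ \cite[Section 5.2]{BGL14}, the condition $\int g=0$, and Lemma \ref{lemtrace} give
$$\vnorm{\omega}_{4}\leq C\vnorm{T_{\sqrt{3}r}\,g}_{2}\leq Cr\vnorm{T_{1/2}g}_{2}\leq Cr\min(1,\sqrt{D}).$$
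Recall that $y$ has only $d$ coordinates. So, for $r$ less than a constant, H\"{o}lder's inequality bounds the integral of the last term of \eqref{pointwise} by $C(r+\vnorm{\omega}_{4})\vnorm{\omega}_{4}^{2}\leq Cr^{3}D$.

The Hermite expansion of $g$ has no constant term, and its linear term is $L\Xi x$. Using Lemma \ref{lemtrace} for the terms of degree at least two,
$$\int\langle L^{-1}\omega,\omega\rangle\leq r^{2}\tr(\Xi^{T}L\Xi)+Cr^{4}\vnorm{T_{1/2}g}_{2}^{2}\leq r^{2}\tr(\Xi^{T}L\Xi)+Cr^{4}D.$$
Insert these bounds into \eqref{expand}, and use \eqref{pbound}, \eqref{qform} and \eqref{momgap}:
$$s\big(P_{z}(\Omega)-J(a)\big)\geq\frac{r^{2}}{2}\big(2D-\tr(\Xi^{T}L\Xi)\big)-Cr^{3}D\geq r^{2}\Big(\frac{c_{0}}{2}-Cr\Big)D.$$
Fixing a sufficiently small $r=r(z,a)$, and recalling that $J(a)=I_{z}(a)$, we conclude that
\begin{equation}\label{maingap}
P_{z}(\Omega)-I_{z}(a)\geq cD.
\end{equation}

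\textbf{Step 4}. We convert \eqref{maingap} into the two stated bounds. Lemma \ref{lemtrace} gives
$$\Big(\sum_{i}\gamma_{n}(\Omega_{i}\triangle\Omega_{i}^{R})\Big)^{2}=2\Big(\int\vnorm{g}\Big)^{2}\leq CD.$$
By the divergence theorem,
$$\tr(U^{T}M)=\sum_{i}\int_{\Omega_{i}}\langle Rz_{i},x\rangle d\gamma_{n}=\sum_{i<j}\vnorm{z_{ij}}\int_{\Sigma_{ij}}\langle N_{ij}^{R},N_{ij}\rangle\gamma_{n}(x)dx.$$
So, by \eqref{dform},
$$\frac{1}{2}\sum_{i<j}\vnorm{z_{ij}}\int_{\Sigma_{ij}}\vnorm{N_{ij}-N_{ij}^{R}}^{2}\gamma_{n}(x)dx=P_{z}(\Omega)-I_{z}(a)+D.$$
By \eqref{maingap}, both quantities are at most $C(P_{z}(\Omega)-I_{z}(a))$.
\end{proof}

\begin{remark}\label{rksharp}
Let $m\geq3$ and $n=d$. Move the points $z_{i}$ smoothly with a parameter $t$, so that the angle between $z_{12}$ and $z_{13}$ changes at a nonzero rate. Let $\Omega^{(t)}$ be the partition \eqref{model} for the new points, with volumes $a$. The function $t\mapsto P_{z}(\Omega^{(t)})$, computed with the original tensions, is smooth and is minimized at $t=0$. So, the deficit is $O(t^{2})$. On the other hand, for every $R$, one of the normals $N_{12},N_{13}$ of $\Omega^{(t)}$ differs from the corresponding normal of $\Omega^{R}$ by at least $c\abs{t}$. Comparing the two partitions in a fixed ball around an interior point of that facet gives $\sum_{i}\gamma_{n}(\Omega_{i}^{(t)}\triangle\Omega_{i}^{R})\geq c\abs{t}$. Therefore, the exponent in Theorem \ref{thm2} is optimal for every $z$ and $a$.
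\end{remark}

\section{Proof of the Standard Simplex Conjecture for Small Correlations}\label{secnoise}

\begin{proof}[Proof of Theorem \ref{thm4}]
Identify $\R^{d}$ with $E$, and let $a\colonequals(1/m,\ldots,1/m)$ and $z_{i}\colonequals e_{i}-a$. Then $Z=K=I$ and $h=0$. By permutation symmetry, $L=\lambda I$ for some $\lambda>0$, and $J(a)=\lambda d$. Constants now depend only on $m$.

By the polar decomposition, $\int\xi x^{T}=\lambda(I+B)R^{T}$, where $R\colon E\to\R^{n}$ is an isometry and $I+B$ is positive semidefinite. Bessel's inequality gives $\vnorm{B}\leq C$. Noise stability is invariant under rotations, so we may take $\xi^{*}$ to be the standard simplex partition determined by $R$. Define $y,g,\ell$ as in Section \ref{sectrace}, and let $\overline{g}\colonequals\int g$. By \eqref{modelmom}, the linear term in the Hermite expansion of $g$ is $\lambda By$.

Let $\Lambda\geq1$ be a radius, to be chosen below. The constants $c,C$ will not depend on $\Lambda$. Define
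$$D_{1}\colonequals\int_{\vnorm{y}\leq\Lambda}\ell,\qquad D_{2}\colonequals\int_{\vnorm{y}>\Lambda}\ell\,e^{-\vnorm{y}^{2}/10},\qquad\epsilon_{\Lambda}\colonequals\sup_{t\geq\Lambda}(1+t)e^{-t^{2}/10}.$$
For $\abs{\rho}\leq1/4$, the Hermite expansion and Lemma \ref{lemtrace} give
\begin{equation}\label{nsexp}
\Stab_{\rho}(\xi)-\Stab_{\rho}(\xi^{*})=2\int\langle T_{\rho}\xi^{*},g\rangle+\vnorm{\overline{g}}^{2}+\rho\lambda^{2}\vnorm{B}^{2}+\mathcal{R},
\end{equation}
where $\abs{\mathcal{R}}\leq16\rho^{2}\vnorm{T_{1/2}g}_{2}^{2}\leq C\rho^{2}(D_{1}+D_{2})$.

\textbf{Step 1}. We estimate the first term on the right of \eqref{nsexp}. Let $\kappa\colonequals\rho/\sqrt{1-\rho^{2}}$, so that $T_{\rho}\xi^{*}(x)=p(\kappa y)$. By symmetry, $p_{i}(k)=p_{j}(k)$ whenever $k_{i}=k_{j}$. So, for all $k\in E$ and $i\neq j$,
$$p_{i}(k)-p_{j}(k)=\theta_{ij}(k)(k_{i}-k_{j}),\qquad\theta_{ij}(k)\colonequals\frac{1}{2}\int_{0}^{1}\Big\langle L\Big(k-\frac{\tau}{2}(k_{i}-k_{j})e_{ij}\Big)e_{ij},e_{ij}\Big\rangle d\tau.$$
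The argument of $L$ here has norm at most $\vnorm{k}$. Therefore $\theta_{ij}(k)\geq ce^{-C\vnorm{k}^{2}}$ by \eqref{lbound}, and $\theta_{ij}(k)\geq\lambda-C\vnorm{k}$ when $\vnorm{k}\leq1$. On $\Omega_{i}^{R}$, we have
$$-\langle T_{\rho}\xi^{*},g\rangle=\kappa\sum_{j\neq i}\xi_{j}\,\theta_{ij}(\kappa y)(y_{i}-y_{j}),\qquad\ell=\sum_{j\neq i}\xi_{j}(y_{i}-y_{j}),$$
and $y_{i}\geq y_{j}$ for all $j$. Since $\kappa/\rho\geq1$, there exists $c_{1}>0$ such that, whenever $\abs{\rho}\Lambda$ is less than a small constant,
\begin{equation}\label{nslin}
-\frac{1}{\rho}\int\langle T_{\rho}\xi^{*},g\rangle\geq(\lambda-C\abs{\rho}\Lambda)D_{1}+c_{1}D_{2}.
\end{equation}

\textbf{Step 2}. We estimate $B$. Let $K'\colonequals(I+B)^{2}$, and let $b\in E$ attain the infimum defining $J(K',a)$. For $B$ near $0$, $b$ is a smooth function of $B$ that vanishes at $0$. In general, $b$ is bounded by Lemma \ref{lemprofile}(ii). So, $\vnorm{b}\leq C\vnorm{B}$. Also, $\vnorm{K'-I}=\vnorm{B(2I+B)}\geq\vnorm{B}$, since $2I+B\geq I$.

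The function $\xi'\colonequals\xi^{*}+g1_{\vnorm{y}\leq\Lambda}$ takes values in $\Delta_{m}$. Since $\langle a,b\rangle=0$, Lemma \ref{lemtangent} gives, for some $c_{2}>0$,
$$\int\langle\xi',(I+B)y+b\rangle\leq F(K',b)=J(K',a)\leq\lambda\tr(I+B)+\Big(\frac{\lambda}{2}-c_{2}\Big)\vnorm{B}^{2}.$$
With $\xi^{*}$ in place of $\xi'$, the left side equals $\lambda\tr(I+B)$. Subtracting,
\begin{equation}\label{nsnear}
\int_{\vnorm{y}\leq\Lambda}\langle g,By+b\rangle\leq D_{1}+\Big(\frac{\lambda}{2}-c_{2}\Big)\vnorm{B}^{2}.
\end{equation}
Lemma \ref{lemtrace}, applied to $\xi^{*}+g1_{\vnorm{y}>\Lambda}$, gives
\begin{equation}\label{nsfar}
\int_{\vnorm{y}>\Lambda}\langle g,By+b\rangle\leq C\vnorm{B}\int_{\vnorm{y}>\Lambda}\vnorm{g}(1+\vnorm{y})\leq C\vnorm{B}\,\epsilon_{\Lambda}\sqrt{D_{2}}.
\end{equation}
The left sides of \eqref{nsnear} and \eqref{nsfar} add up to $\lambda\vnorm{B}^{2}+\langle\overline{g},b\rangle$. Therefore
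$$\Big(\frac{\lambda}{2}+c_{2}\Big)\vnorm{B}^{2}\leq D_{1}+C\vnorm{B}\big(\vnorm{\overline{g}}+\epsilon_{\Lambda}\sqrt{D_{2}}\big).$$
By the AM-GM inequality, there exists $c_{3}>0$ such that
\begin{equation}\label{nsquad}
\lambda^{2}\vnorm{B}^{2}\leq(2\lambda-c_{3})D_{1}+C\epsilon_{\Lambda}^{2}D_{2}+C\vnorm{\overline{g}}^{2}.
\end{equation}

\textbf{Step 3}. Combining \eqref{nsexp}, \eqref{nslin} and \eqref{nsquad},
\begin{align*}
&\frac{1}{\rho}\Big(\Stab_{\rho}(\xi)-\Stab_{\rho}(\xi^{*})-\vnorm{\overline{g}}^{2}\Big)\\
&\qquad\leq-(c_{3}-C\abs{\rho}\Lambda)D_{1}-(2c_{1}-C\epsilon_{\Lambda}^{2}-C\abs{\rho})D_{2}+C\vnorm{\overline{g}}^{2}.
\end{align*}
First choose $\Lambda$ so that $C\epsilon_{\Lambda}^{2}\leq c_{1}$. Then choose $\rho_{m}$ so that the right side is at most $-c(D_{1}+D_{2})+C\vnorm{\overline{g}}^{2}$ for $\abs{\rho}\leq\rho_{m}$, and so that $C\rho_{m}\leq1$. These choices depend only on $m$.

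In case (i) of Conjecture \ref{conj1}, we have $\overline{g}=0$, so
$$\Stab_{\rho}(\xi)\leq\Stab_{\rho}(\xi^{*})-c\rho(D_{1}+D_{2}).$$
In case (ii), multiplying by $\rho<0$ gives
$$\Stab_{\rho}(\xi)\geq\Stab_{\rho}(\xi^{*})+c\abs{\rho}(D_{1}+D_{2})+(1-C\abs{\rho})\vnorm{\overline{g}}^{2}.$$
In either case, equality in the conjecture forces $\ell=0$ almost everywhere, and then $\xi=\xi^{*}$ almost everywhere.
\end{proof}

\section{Comments on Larger Correlations and More Sets}\label{secconc}

We have not proven Conjecture \ref{conj1} in full. The number $\rho_{m}$ is not explicit, and we do not claim that it reaches the value $1/(m-1)$ relevant to MAX-$m$-CUT. For every $0<\rho<1$, and for all volumes $a$, Lemma \ref{lemmono} does give the sharp inequality
$$\int_{\R^{n}}J(T_{\rho}\xi)d\gamma_{n}\geq\sqrt{1-\rho^{2}}\,J(a),\qquad\text{where }\xi=\sum_{i}e_{i}1_{\Omega_{i}},\quad a=\int_{\R^{n}}\xi d\gamma_{n}.$$
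Conjecture \ref{conj1}(i) asks for the corresponding extremal property with $-\vnorm{u}^{2}$ in place of $J(u)$. When the volumes are equal, the Hessians of these two functions are proportional at $a$, which is why small correlations are accessible. Away from $a$ they are not proportional, and the counterexample of \cite{HMN16} shows that a proof for all $\rho$ must make essential use of the equal volumes.

For equal tensions and $m>n+1$, Theorem \ref{thm1} gives a lower bound that is not attained, by Theorem \ref{thm2}. Corollary \ref{cor1} identifies minimizers only among partitions with prescribed adjacencies. The unrestricted problem in that range is not resolved here.

\end{document}
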